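\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}{Example}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\hP}{\widehat{\mathbb{P}}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
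\newcommand{\sH}{\mathsf{H}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\ba}{\boldsymbol{a}}
\newcommand{\bet}{\boldsymbol{\eta}}
\newcommand{\br}{\boldsymbol{r}}
\newcommand{\bm}{\boldsymbol{m}}
\DeclareMathOperator{\WP}{WP}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Poi}{Poi}
\def\mqcut{{\sf MaxCut}_\kappa}

\title[An exact formula for MAX $\kappa$-CUT]{An exact formula for MAX $\kappa$-CUT on sparse random graphs and the degree at which it breaks down}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limiting Max $\kappa$-cut of the Erd\H{o}s--R\'enyi graph of fixed average degree $c$, for all large $\kappa$ and all $c\le\kappa^{7-4\sqrt2-\eps}$. It is given exactly by the one-step replica symmetry breaking formula of the cavity method. The exponent $7-4\sqrt2\approx1.343$ is optimal: for every $c\ge\kappa^{7-4\sqrt2+\eps}$ the formula is strictly larger than the true value. The cuts are constructed by planting a fixed point of Warning Propagation and showing that this changes the law of the graph by a negligible amount of entropy.
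\end{abstract}

\maketitle

\section{Introduction}

Many problems on networks ask for a division of the vertices into a given number of groups, with as many edges as possible running between different groups. Such problems are hard in the worst case, and sparse random graphs are the standard setting in which to ask for the typical optimum. This paper answers that question for the Max $\kappa$-cut, at fixed average degree and with no error term, when $\kappa$ is large and the degree is below a certain power of $\kappa$.

For a graph $G=(V,E)$ and $\sigma\in[\kappa]^V$, let $H_G(\sigma)$ be the number of monochromatic edges. Then
\[
\mqcut(G)=|E|-\min_\sigma H_G(\sigma),
\]
so we are asking for the ground state of the Potts antiferromagnet on $G$. For $G_N\sim G(N,c/N)$, Bayati, Gamarnik and Tetali \cite{BGT} proved that $\mqcut(G_N)/N$ converges, in probability and in mean, to a constant $\fm_\kappa(c)$.

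This constant is understood at the two ends of the range of $c$. As $c\to\infty$, the work of Dembo, Montanari and Sen \cite{DMS}, Sen \cite{Sen}, and Jagannath, Ko and Sen \cite{JKS} expresses it, up to an error $o(\sqrt c)$, through the ground state of a Potts spin glass. The paper \cite{JKS} also treats inhomogeneous graphs. For $c$ up to about $2\kappa\log\kappa$ the graph is $\kappa$-colorable \cite{AN,COV}, and $\fm_\kappa(c)=c/2$. In between there are explicit bounds \cite{CMS} and interpolation bounds \cite{CDGS,ACG}. Very recently, following the proofs of the M\'ezard--Parisi formula for Ising spins \cite{OAI,PanMP}, Panchenko \cite{PanPotts} showed that the Potts free energy is an infimum over hierarchical trials of unbounded depth. His theorem does not say what depth is needed or what the optimal trial is.

Physicists make a much more specific prediction \cite{MPzero,MPWZ,KPW}. For some range of degrees beyond colorability, one step of replica symmetry breaking (1RSB) should be exact. It should then lose its stability in a transition of the kind found by Gardner \cite{Gardner} and by Gross, Kanter and Sompolinsky \cite{GKS}. The closest rigorous results are the confirmation of 1RSB predictions for the $k$-SAT threshold and for independent sets in regular graphs by Ding, Sly and Sun \cite{DSS,DSSind}, and the theorem of Bartha, Sun and Zhang \cite{BSZ} that 1RSB fails for regular MAX-NAE-SAT at high density. We prove both halves of the prediction for the Max $\kappa$-cut.

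Let us describe the formula. A \emph{warning} is an element of $\cV=[\kappa]\cup\{*\}$. For a finite list $\ba=(a_i)$ of warnings, let $n_b$ be the number of entries equal to the color $b$, and put
\[
\cE(\ba)=\min_{b\in[\kappa]}n_b,\qquad M(\ba)=\{b\in[\kappa]:n_b=\cE(\ba)\},\qquad
\WP(\ba)=\begin{cases}b&\text{if }M(\ba)=\{b\},\\ *&\text{if }|M(\ba)|\ge2.\end{cases}
\]
A \emph{label} $\eta\in[0,1]$ defines a law $q_\eta$ on $\cV$, with mass $\eta/\kappa$ on each color and $1-\eta$ on $*$. Fix $y\in(0,\infty)$ and write $\gamma=1-e^{-y}$. For a list of labels $\bet$ and independent $a_i\sim q_{\eta_i}$, set
\[
z(\bet)=\E e^{-y\cE(\ba)},\qquad F(\bet)=\E\big[e^{-y\cE(\ba)};\WP(\ba)\ne*\big]\big/z(\bet).
\]
Given a probability measure $\pi$ on $[0,1]$, take $\eta_i$ i.i.d.\ from $\pi$ and an independent $D\sim\Poi(c)$, and define
\begin{equation}\label{eq:Phi}
\Phi(y,\pi)=\E\log z(\eta_1,\dots,\eta_D)-\frac c2\,\E\log\Big(1-\frac{\gamma\eta_1\eta_2}{\kappa}\Big),\qquad
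\cP_\kappa(c)=\frac c2+\inf_{y,\pi}\frac{\Phi(y,\pi)}y .
\end{equation}
We write $T\pi$ for the law of $F(\eta_1,\dots,\eta_D)$, and $\Sigma=\Phi-y\,\partial_y\Phi$. These are the survey propagation map and the complexity of the physics literature.

\begin{theo}\label{thm:main}
For every $\eps>0$ there is $\kappa_0$ such that the following holds for all $\kappa\ge\kappa_0$.
\begin{enumerate}
\item If $0<c\le\kappa^{7-4\sqrt2-\eps}$, then $\fm_\kappa(c)=\cP_\kappa(c)$. Moreover, either this value is $c/2$, or the infimum in \eqref{eq:Phi} is attained at a pair with $T\pi=\pi$ and $\Sigma(y,\pi)=0$.
\item If $c\ge\kappa^{7-4\sqrt2+\eps}$, then $\fm_\kappa(c)<\cP_\kappa(c)$.
\end{enumerate}
\end{theo}

\begin{remark}
Here is an informal account of the exponent. In a good cut, a vertex has nearly a tie between its two best colors with probability about $(c/\kappa)^{-1/2}\kappa^{-\theta}$, where $\theta=3-2\sqrt2$. Recoloring one vertex changes two of the color counts at each of its $c$ neighbors, and so disturbs about $(c/\kappa)^{1/2}\kappa^{-\theta}$ of them. This number equals one at $c=\kappa^{1+2\theta}=\kappa^{7-4\sqrt2}$. The mechanism is the bug proliferation of \cite{KPW}. We have not found the exponent in the literature. The theorem says nothing about small $\kappa$ or about degrees within a factor $\kappa^{\eps}$ of the transition, and part (2) does not identify $\fm_\kappa(c)$.
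\end{remark}

\subsection{The Planted Model}

The inequality $\fm_\kappa\le\cP_\kappa$ follows from known interpolation bounds. For the converse we generate a graph together with a consistent system of warnings, and show that its law is close to that of $G_N$. This is quiet planting \cite{AC,KZ}, applied to warnings instead of colors. It rests on a general theorem, which we now state.

Let $\cX$ be a finite set with an involution $x\mapsto\bar x$. A \emph{star} is a random vector $X=(x_1,\dots,x_D)$ with entries in $\cX$, of bounded length, whose entries are exchangeable given $D$. Put $\bar c=\E D>0$ and $p(x)=\E\#\{i:x_i=x\}/\bar c$, and assume that $p(x)=p(\bar x)>0$ for all $x$. Let $\mathfrak S$ be a finite group acting on $\cX$ that commutes with the involution and preserves the law of $X$.

Take i.i.d.\ stars $X_1,\dots,X_N$, and give vertex $v$ one half-edge for each entry of $X_v$. Choose uniformly a maximum matching of the half-edges in which the value $x$ may be paired only with $\bar x$. It misses $O(\sqrt N)$ half-edges in expectation. Pair these at random, forget the values, and call the resulting configuration $G_N^*$. Let $G_N^0$ be the configuration with the same law of degrees and a uniform pairing. In both models one half-edge stays unpaired if their number is odd.

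A \emph{channel} $W$ assigns to each $x\in\cX$ a law $W(\cdot|x)$ on a Polish space. Two channels are \emph{equivalent} if, for $x\sim p$, the posterior of $x$ has the same law under both. Each can then be simulated from the other, so they are interchangeable under any prior. For $t\in(0,1)$, let $W^t$ report the output of $W$ with probability $t$ and a blank otherwise.

The channel $\mathsf T_tW$ acts on $x$ as follows. Sample a size-biased star with a uniformly marked entry, conditioned on that entry being $x$. Report its length and, for each other entry $x_i$, an independent output of $W^t(\cdot|\bar x_i)$. We call $W$ \emph{invariant} if it is equivalent to $\mathsf T_tW$ and the law of its posterior is $\mathfrak S$-invariant. Finally, writing $\sI$ for mutual information, put
\[
B_t(W)=\frac{\bar c}2\,\sI(x;Y,Y')-\sI(X;Y_1,\dots,Y_D\mid D).
\]
Here $x\sim p$, and $Y\sim W(\cdot|x)$, $Y'\sim W(\cdot|\bar x)$ and $Y_i\sim W^t(\cdot|\bar x_i)$ are conditionally independent.

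\begin{theo}\label{thm:planted}
For every $t\in(0,1)$,
\[
\limsup_{N\to\infty}\frac1N\KL(G_N^*\,\|\,G_N^0)\le\sup_{W\text{ invariant}}B_t(W)+2(1-t)\bar c\log|\cX| .
\]
\end{theo}

Bounds of this form for planted factor graphs are due to Coja-Oghlan, Krzakala, Perkins and Zdeborov\'a \cite{CKPZ}, and like them we use the pinning lemma of Montanari \cite{Montanari}. Two obstacles are specific to our problem. First, warnings obey exact matching constraints along the edges. We therefore replace the Aizenman--Sims--Starr scheme by a counting inequality in the spirit of \cite{Bowen,BS}, applied to many replicas. Second, we need the supremum to run only over symmetric channels, so as to exclude channels that reveal some color classes and hide the others. We obtain this symmetry from a blowing-up argument as in \cite{AGK}.

\subsection{Applications}

\begin{exam}[Evaluating the formula]
The proof shows that the optimization over $\pi$ in Theorem \ref{thm:main}(1) can be dispensed with. For the relevant values of $y$, the iterates of $T$ started at $\delta_1$ converge geometrically to a fixed point $\pi_y$ (Lemma \ref{lem:SP}). The Max $\kappa$-cut is then found by solving the scalar equation $\Sigma(y,\pi_y)=0$; see Section \ref{sec:main}.
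\end{exam}

\begin{exam}[Block models]
Consider the inhomogeneous graph of \cite{JKS} with a positive semidefinite block kernel $\mathbf K$ and block proportions $\rho^s$. Suppose that all expected degrees equal $c$, that is, $\sum_{s'}\mathbf K(s,s')\rho^{s'}=1$ for all $s$. Its Max $\kappa$-cut also converges to $\fm_\kappa(c)$, so Theorem \ref{thm:main} applies to it. This follows from the interpolation of \cite{BGT}. A new edge raises $\min H$ exactly when its endpoints have the same color in every optimal coloring. That is an equivalence relation, so in the Poissonized model $\E\min H$ is monotone in the kernel for the positive semidefinite order. In this order $\mathbf K$ lies between the constant kernel $1$ and the kernel $\operatorname{diag}(1/\rho^s)$. The latter gives a disjoint union of Erd\H{o}s--R\'enyi graphs of degree $c$.
\end{exam}

\subsection{Outline}
Section \ref{sec:ties} estimates the probability of a near tie and constructs $\pi_y$. Section \ref{sec:char} shows that the limiting form of $B_t$ is nonpositive at every symmetric fixed point. Section \ref{sec:upper} records the interpolation bound, and Section \ref{sec:pin} proves Theorem \ref{thm:planted}. Section \ref{sec:lower} applies that theorem to a discretized system of warnings and extracts a cut. The two parts of Theorem \ref{thm:main} are proved in Sections \ref{sec:main} and \ref{sec:large}.

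\section{Ties and the Survey Fixed Point}\label{sec:ties}

Throughout, $L=\log\kappa$, $\lambda=c/\kappa$, $\theta=3-2\sqrt2$, and
\[
\psi(x)=x+(1-x)\log(1-x)=\sum_{j\ge2}\frac{x^j}{j(j-1)} .
\]
Thus $x^2/2\le\psi(x)\le x^2$ on $[0,1]$, and $\psi(\gamma)=\int_0^yse^{-s}\,ds$. We may assume $\eps<0.1$, and we take $\kappa$ large in terms of $\eps$. In Sections \ref{sec:ties}, \ref{sec:char}, \ref{sec:main} and \ref{sec:large}, asymptotic notation refers to $\kappa\to\infty$, uniformly in $c$, $y$ and $\pi$.

Let $\chi(a,a')=\exp(-y\one\{a=a'\ne*\})$. Adding a warning $a_0$ to $\ba$ raises $\cE$ exactly when $a_0=\WP(\ba)\neq*$. Hence
\begin{equation}\label{eq:add}
e^{-y\cE(a_0,\ba)}=e^{-y\cE(\ba)}\chi(a_0,\WP(\ba)),\qquad z(\eta_0,\bet)=z(\bet)\big(1-\gamma\eta_0F(\bet)/\kappa\big).
\end{equation}

Under $\P$, the \emph{inputs} $(\eta_i,a_i)_{i\le D}$ are i.i.d.\ with $\eta_i\sim\pi$ and $a_i\sim q_{\eta_i}$, and $D\sim\Poi(c)$. Put
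\[
A=\prod_i(1-\gamma\eta_i/\kappa)=\E[e^{-yn_1}|\bet],\qquad\text{so that}\qquad A\le z\le\kappa A .
\]
We use two tilts of $\P$: the \emph{cavity law} $\C$, with density $e^{-y\cE}/z$, and the law $\hP$, with density $e^{-yn_1}/A$. Neither changes the law of the labels. Under $\C$, given the labels, $\WP(\ba)$ has law $q_F$. Under $\hP$ the inputs still form a Poisson process. Since $e^{-y\cE}=\sum_{b\in M}e^{-yn_b}/|M|$, every $f$ that is invariant under permutations of the colors satisfies
\begin{equation}\label{eq:tilt}
\E_\C f=\hE[\varrho f],\qquad \varrho=\frac{\kappa A}{z}\,\frac{\one\{1\in M\}}{|M|}.
\end{equation}
We also note that if $\xi\in[0,1]$ has mean $\eta/\kappa$ and $g=(1-\gamma\xi)/(1-\gamma\eta/\kappa)$, then
\begin{equation}\label{eq:g}
\E g\log g=\frac{\E\psi(\gamma\xi)-\psi(\gamma\eta/\kappa)}{1-\gamma\eta/\kappa},\qquad \E g\log^2g\le\E(g-1)^2\le\frac{2\gamma^2\eta}\kappa .
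\end{equation}

\begin{lem}\label{lem:z}
Suppose that $\lambda\psi(\gamma)\ge1.25L$ and $\int\eta\,d\pi\ge0.95$, and let $\cT=\{\sum_i\eta_i\ge0.9c\}$. Then $z\ge(1-O(1/L))\kappa A$ on $\cT$, and $\E[A^{-2};\cT^c]\le e^{-c/2000}$.
\end{lem}

\begin{proof}
Condition on labels in $\cT$, and let $S=\psi(\gamma)\sum_i\eta_i/\kappa\ge1.125L$. Under $\hP$, the variable $Y=\log(e^{-yn_1}/A)$ is a sum of independent terms. By \eqref{eq:g} it has mean $(1+O(1/\kappa))S$ and variance $O(S)$, so $\hP(Y<1.1L)=O(1/L)$. For $b\ne1$ we have $\hE e^{-yn_b}/A=A^{-2}\prod_i(1-2\gamma\eta_i/\kappa)\le1$. By Markov's inequality, the probability that $e^{-yn_b}/A\ge\kappa^{1.1}$ for some $b\neq 1$ is at most $\kappa^{-0.1}$. Thus $M=\{1\}$ with probability $1-O(1/L)$, and the first claim follows from $\hE[\varrho|\bet]=1$. The second follows by Cauchy--Schwarz from the Chernoff bound $\P(\cT^c)\le e^{-c/800}$ and from $\E A^{-4}\le e^{5\lambda}$.
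\end{proof}

Since $c\ge\kappa L$ here, $e^{-c/2000}$ is smaller than any power of $\kappa$. In the rest of this section and in Sections \ref{sec:char} and \ref{sec:lower}, we put $\eps_1=\eps/20$ and assume that
\begin{equation}\label{eq:range}
(2-\eps_1)L\le\lambda\le\kappa^{2\theta-\eps},\qquad y\in\cJ:=\{y:|\Lambda(y)-1|\le\eps_1\},\quad\text{where }\Lambda(y)=\frac{\lambda\psi(\gamma)}{2L}.
\end{equation}
In particular $\lambda\gamma^2\le4.1L$ and $\lambda\le\kappa^{0.35}$. Let $\cK$ be the set of $\pi$ with $\int(1-\eta)\,d\pi\le1/L$. Near ties are measured by
\[
M^+(\ba)=\{b:n_b\le\cE(\ba)+2\},\qquad \Theta(\ba)=|M^+(\ba)|^2\,\one\{|M^+(\ba)|\ge2\}.
\]
Adding a warning $a_0$ can change $\WP(\ba)$ only if $|M^+(\ba)|\ge2$ and $a_0\in M^+(\ba)$. The next estimate is the source of the exponent. We state it for noisy copies of the warnings.

\begin{lem}\label{lem:tie}
There is $\eps_2=\eps_2(\eps)>0$ with the following property. Let $\pi\in\cK$, and attach a further warning $\hat a_i$ to each input. Suppose that under $\P$ the triples $(\eta_i,a_i,\hat a_i)$ are i.i.d., their law is invariant under permutations of the colors, and $\P(\hat a_i\ne a_i)\le\eps_2$. Then
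\[
\E_\C\Theta(\hat\ba)\le\kappa^{-\eps/4}/\lambda .
\]
\end{lem}

\begin{proof}
By \eqref{eq:tilt} and Lemma \ref{lem:z}, it suffices to bound $\hE\Theta(\hat\ba)$. Under $\hP$ the color counts of $\hat\ba$, which we denote by $n_b$ in this proof, are independent Poisson variables with means
\[
c\,\E\frac{\one\{\hat a=b\}(1-\gamma\one\{a=1\})}{1-\gamma\eta/\kappa}.
\]
By symmetry the means for $b\ge2$ have a common value $\mu=\lambda(1+O(\eps_2)+o(1))$. The mean of $n_1$ is $\mu(1-\gamma')=\mu e^{-y'}$, where $\gamma\ge\gamma'\ge\gamma(1-O(\eps_2)-o(1))$. The function $\psi(x)/x^2$ is continuous and positive on $[0,1]$, so for small $\eps_2$ we have $2(1-3\eps_1)L\le\mu\psi(\gamma')\le3L$.

\emph{Step 1.} Let $\Gamma$ be the difference between the two smallest counts. If $\Gamma\le s$, then $n_b\le n_1+s$ for some $b\ge2$. We bound this probability by Gallager's method \cite{Gallager}. Put $\rho=\sqrt2-1$, $\hat y=\min(y',\sqrt L)$ and $t=\hat y/(1+\rho)$. Since $n_1$ is dominated by $\Poi(\mu e^{-\hat y})$,
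\[
\hP(\Gamma\le s)\le\hE\big(\kappa\,\hP(n_2\le n_1+s|n_1)\big)^\rho\le\kappa^\rho e^{\rho ts}\,\hE e^{\rho tn_1}\big(\hE e^{-tn_2}\big)^\rho\le\kappa^\rho e^{\rho ts}e^{-\mu h_\rho(\hat y)},
\]
where $h_\rho(y)=\rho+e^{-y}-(1+\rho)e^{-y/(1+\rho)}$. For any $\rho>0$ we have $h_\rho(0)=0$ and $h_\rho'(y)=e^{-y}(e^{\rho y/(1+\rho)}-1)$. Hence
\begin{equation}\label{eq:h}
h_\rho(y)\ge\frac\rho{1+\rho}\,\psi(1-e^{-y}).
\end{equation}
Our choice of $\rho$ gives $\rho-2\rho/(1+\rho)=-\theta$. Therefore
\begin{equation}\label{eq:gallager}
\hP(\Gamma\le s)\le\kappa^{-\theta+2\eps_1+o(1)}\qquad\text{whenever }\hat ys=o(L).
\end{equation}

\emph{Step 2.} We claim that $\hP(\Gamma\le2)\le\mu^{-1/2}\kappa^{-\theta+2\eps_1+o(1)}$. For $\mu\le L^4$ this is \eqref{eq:gallager}. Let $\mu>L^4$. Then $y'=O(\sqrt{L/\mu})$, and with probability $1-e^{-\Omega(L^2)}$ all counts exceed $\mu-L\sqrt\mu$. Take such a vector of counts with $\Gamma\le2$, and lower its first smallest entry by some $1\le j\le s_0:=\lfloor\sqrt\mu/L\rfloor$. This multiplies its probability by at least $(1-2L/\sqrt\mu)^{s_0}\ge e^{-3}$. The new vector has $\Gamma\le s_0+2$, and it arises in at most three ways. So
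\[
\hP(\Gamma\le2)\le3e^3s_0^{-1}\,\hP(\Gamma\le s_0+2)+e^{-\Omega(L^2)},
\]
and the claim follows from \eqref{eq:gallager}.

\emph{Step 3.} Let $j$ be the least integer with $(\kappa-1)\hP(n_2\le j)\ge L^2$. Then $j\ge1$, and $j\ge\mu/2$ if $\mu\ge20L$. With probability at least $1-e^{-L^2}$ the smallest count is at most $j$. Since $\hP(n_2\le i)\le(1+\mu/i)\hP(n_2\le i-1)$, the expected number of $b\ge2$ with $n_b\le j+2$ is at most $L^2(1+\mu/j)^3\le L^6$. Hence $|M^+|\le L^7$ with probability at least $1-2e^{-L^2}$.

Steps 2 and 3 give $\lambda\E_\C\Theta(\hat\ba)\le\lambda^{1/2}\kappa^{-\theta+2\eps_1+o(1)}$, which is at most $\kappa^{-\eps/4}$ by \eqref{eq:range}.
\end{proof}

Write $\bar\Theta(\bet)=\E_\C[\Theta(\ba)|\bet]$.

\begin{lem}\label{lem:SP}
The function $\eta_0\mapsto F(\eta_0,\bet)$ is Lipschitz with constant $2\bar\Theta(\bet)/\kappa$. The map $T$ has a unique fixed point $\pi_y$ in $\cK$, which is continuous in $y$. Moreover, consider a $\Poi(c)$ Galton--Watson tree with i.i.d.\ labels from $\pi_y$ at depth $\ell$, propagated toward the root by $F$. The label of the root is within $2^{-\ell}$ in $L^1$ of a function of the tree alone.
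\end{lem}

\begin{proof}
By \eqref{eq:add},
\[
1-F(\eta_0,\bet)=\frac{1-F(\bet)+\frac{\eta_0}\kappa\sum_b\E_\C\big[\chi(b,\WP(\ba))\one\{\WP(b,\ba)=*\}-\one\{\WP(\ba)=*\}\,\big|\,\bet\big]}{1-\gamma\eta_0F(\bet)/\kappa}.
\]
The $b$th term inside the expectation is bounded by one, and it vanishes unless $b\in M^+$ and $|M^+|\ge2$. So the sum is at most $\bar\Theta/2$ in absolute value, while $1-F\le\bar\Theta/4$. Differentiating gives the Lipschitz bound.

By Lemma \ref{lem:tie} with $\hat\ba=\ba$, we have $T\cK\subset\cK$. Now let $(\eta_i,\eta_i')$ be i.i.d.\ pairs with both marginals in $\cK$. Replace each $\eta_i$ by $\eta_i'$ at an independent uniform time in $[0,1]$. At any time the labels are i.i.d.\ from a law in $\cK$. So the Mecke formula and Lemma \ref{lem:tie} give
\[
\E|F(\bet)-F(\bet')|\le c\cdot\frac2\kappa\cdot\frac{\kappa^{-\eps/4}}\lambda\,\E|\eta_1-\eta_1'|\le\frac12\E|\eta_1-\eta_1'| .
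\]
Thus $T$ is a contraction of $\cK$ in the Wasserstein distance. Continuity in $y$ follows from uniqueness and compactness. For the last claim, compare with the labels propagated from all ones at depth $\ell$.
\end{proof}

\section{Invariant Refinements and their Characterization}\label{sec:char}

A \emph{refinement} of $\pi$ is the law $\Pi$ of a pair $(\eta,r)$, where $\eta\sim\pi$ and $r$ is a probability vector on $\cV$ with $\E[r|\eta]=q_\eta$. One should think of $r$ as the posterior of a warning given some data. Let $(\eta_i,r_i)$ be i.i.d.\ from $\Pi$, and let $a_i\sim r_i$ independently. With $\br=(r_i)_{i\le D}$ and $o\in\cV$, put
\[
Z_o=\E[e^{-y\cE(\ba)};\WP(\ba)=o\,|\,\br],\qquad Z=\sum_oZ_o,\qquad
\cL_v=\frac Z{z},\qquad \cL_e=\frac{1-\gamma\langle r_1,r_2\rangle}{1-\gamma\eta_1\eta_2/\kappa},
\]
where $\langle r_1,r_2\rangle=\sum_{b\in[\kappa]}r_1(b)r_2(b)$. Define
\[
\cB(\Pi)=\E\cL_v\log\cL_v-\frac c2\,\E\cL_e\log\cL_e .
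\]
There are two extreme refinements: $\Pi_0$, for which $r$ is a point mass, and $\Pi_1$, for which $r=q_\eta$. They satisfy
\begin{equation}\label{eq:extreme}
\cB(\Pi_0)=-\Sigma(y,\pi),\qquad\cB(\Pi_1)=0 .
\end{equation}
These definitions and \eqref{eq:extreme} make sense for all $c$, $y$ and $\pi$. We call $\Pi$ \emph{invariant} if it is preserved by permutations of the colors and, with $r'=(Z_o/Z)_{o\in\cV}$,
\begin{equation}\label{eq:RDE}
\E f(\eta,r)=\E\big[\cL_v\,f(F(\bet),r')\big]\qquad\text{for all bounded measurable }f .
\end{equation}

\begin{theo}\label{thm:char}
Under \eqref{eq:range} we have $\Sigma(y,\pi_y)=(1-\Lambda(y)+o(1))L$. If $\Sigma(y,\pi_y)\ge0$, then $\cB(\Pi)\le0$ for every invariant refinement $\Pi$ of $\pi_y$.
\end{theo}

We distinguish three cases according to the overlap $Q=\kappa\,\E r(1)^2\in[0,1]$. In the three lemmas below, $\Pi$ is an invariant refinement of $\pi_y$. We write $B_b=\prod_i(1-\gamma r_i(b))=\E[e^{-yn_b}|\br]$.

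\begin{lem}\label{lem:low}
If $Q\le0.01$, then $\Pi=\Pi_1$.
\end{lem}

\begin{proof}
Let $V=\E\|r-q_\eta\|_2^2$. On the event $Z\ge z/2$,
\[
\cL_v\|r'-q_F\|_2^2=\frac{\|(Z_o)_o-Zq_F\|_2^2}{zZ}\le\frac4{z^2}\Big(\|(Z_o)_o-zq_F\|_2^2+(Z-z)^2\Big).
\]
On the complementary event the left side is at most $1\le4(Z-z)^2/z^2$. So \eqref{eq:RDE} gives
\begin{equation}\label{eq:V}
V\le4\,\E\Big[z^{-2}\Big(\sum_o\Var(Z_o|\bet)+\Var(Z|\bet)\Big)\Big].
\end{equation}

By symmetry, $\Cov(r(b),r(b')|\eta)=\alpha(\one\{b=b'\}-1/\kappa)+w/\kappa^2$ for colors $b,b'$. Here $\alpha=\alpha(\eta)\ge0$ and $w=\Var(r(*)|\eta)$ satisfy $\E\alpha\le2V/\kappa$ and $\E w\le V\le1$. Let $f$ be a function of the color counts $n$, let $\bar f=\E[f(n)|\br]$, and put $g_b=\E[f(n+e_b)-f(n)|\br]$ and $\bar g=\kappa^{-1}\sum_bg_b$. Since $\bar f$ is affine in each $r_i$, the Efron--Stein inequality, the Mecke formula and \eqref{eq:add} give
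\begin{equation}\label{eq:ES}
\E\frac{\Var(\bar f|\bet)}{z^2}\le2cV\,\E\Big[z^{-2}\Big(\frac2\kappa\sum_b(g_b-\bar g)^2+\bar g^2\Big)\Big]\le6\lambda V\,\E\Big[z^{-2}\sum_bg_b^2\Big].
\end{equation}
Put $\gamma_2=1-e^{-y/2}$ and, for $b\ne b'$,
\[
B_{bb'}=\E[e^{-y(n_b+n_{b'})/2}|\br]=\prod_i\big(1-\gamma_2r_i(b)-\gamma_2r_i(b')\big).
\]
The increments of the three kinds of $\bar f$ are as follows.
\begin{itemize}
\item If $\bar f=Z_{b'}$ for a color $b'$, then $|g_{b'}|\le B_{b'}$. For $b\ne b'$ the increment vanishes unless $M=\{b,b'\}$, so $|g_b|\le B_{bb'}$.
\item If $\bar f=Z_*$, the increment is $-e^{-y\cE}$ when $M=\{b,b'\}$ for some $b'\neq b$. It is $e^{-y(\cE+1)}$ when $M=\{b\}$ and some $n_{b'}$ equals $\cE+1$. It vanishes otherwise. So $|g_b|\le\sum_{b'\ne b}B_{bb'}$.
\item If $\bar f=Z$, then $g_b=-\gamma Z_b$.
\end{itemize}
The Poisson generating function gives
\[
\E\frac{B_1^2}{A^2}\le e^{(1+o(1))\lambda\gamma^2Q}\le\kappa^{0.05},\qquad
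\E\frac{B_{12}^2}{A^2}\le e^{-2\lambda\gamma_2^2(1-2Q-o(1))}\le\kappa^{-1.9}.
\]
In the second bound we used $2\gamma_2-\gamma=\gamma_2^2\ge\psi(\gamma)/2$, which is \eqref{eq:h} with $\rho=1$. By Lemma \ref{lem:z}, $\E B_1^2/z^2=O(\kappa^{-1.95})$ and $\E B_{12}^2/z^2=O(\kappa^{-3.9})$. Hence \eqref{eq:ES} yields
\[
\sum_o\E\frac{\Var(Z_o|\bet)}{z^2}=O(\lambda\kappa^{-0.9})V .
\]
For $\bar f=Z$ we use the first inequality in \eqref{eq:ES}. The means $\E[Z_b|\bet]$ do not depend on $b$, so $\E[\sum_b(g_b-\bar g)^2|\bet]\le\sum_b\Var(Z_b|\bet)$. Also $\bar g^2\le\kappa^{-1}\sum_bB_b^2$. Thus $\E\Var(Z|\bet)/z^2=O(\lambda^2\kappa^{-0.9})V$. Since $\lambda\le\kappa^{0.35}$, \eqref{eq:V} gives $V\le V/2$.
\end{proof}

\begin{lem}\label{lem:high}
If $Q\ge1-\eps_2$, then $\Pi=\Pi_0$.
\end{lem}

\begin{proof}
Let $\hat a_i$ be a second independent sample from $r_i$, and let $u=\P(a_i\ne\hat a_i)=1-\E\|r\|_2^2\le\eps_2$. Under $\C$, the vector $r'$ is the posterior of $\WP(\ba)$ given $(\bet,\br)$, and $\WP(\hat\ba)$ is a randomized estimator based on these data. Since $1-\|r'\|_2^2\le2(1-\max_or'(o))$, equation \eqref{eq:RDE} gives
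\[
u\le2\,\C\big(\WP(\ba)\ne\WP(\hat\ba)\big).
\]
Replace each $a_i$ by $\hat a_i$ at an independent uniform time, and let $\ba^s$ be the list at time $s\in[0,1]$. The $i$th replacement changes $\WP$ only if $a_i\ne\hat a_i$, and the set $M^+$ of the other warnings has at least two elements and contains $a_i$ or $\hat a_i$. Under $\P$, a given set $S$ of colors contains one of two distinct warnings $a_i,\hat a_i$ with probability at most $2u|S|/\kappa$. By \eqref{eq:add}, adding an input multiplies the density of $\C$ by at most $2$. The Mecke formula and Lemma \ref{lem:tie} now give
\[
u\le8\lambda u\int_0^1\E_\C\Theta(\ba^s)\,ds\le8\kappa^{-\eps/4}u ,
\]
so $u=0$.
\end{proof}

\begin{lem}\label{lem:mid}
Let $x=\kappa\,\E\psi(\gamma r(1))/\psi(\gamma)$. Then $Q/2\le x\le Q$, and
\[
\cB(\Pi)\le\big((2\Lambda x-1)_+-\Lambda x^2+o(1)\big)L .
\]
\end{lem}

\begin{proof}
We have $x=\sum_{j\ge2}w_jQ_j$, where $Q_j=\kappa\E r(1)^j\le Q_2=Q$ and $w_j=\gamma^j/(j(j-1)\psi(\gamma))$. The weights $w_j$ sum to one and $w_2\ge1/2$, which proves the first claim.

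For the edge term, note that $\E\langle r_1,r_2\rangle^j\ge Q_j^2/\kappa$. By \eqref{eq:g} and Jensen's inequality,
\[
\frac c2\,\E\cL_e\log\cL_e\ge\frac c2\Big(\E\psi(\gamma\langle r_1,r_2\rangle)-\frac{\gamma^2}{\kappa^2}\Big)\ge\frac{\lambda\psi(\gamma)}2\sum_jw_jQ_j^2-o(1)\ge\Lambda x^2L-o(1).
\]

For the vertex term, put $U=\big(\log(\sum_bB_b/z)\big)_+$. Since $Z\le\sum_bB_b$, symmetry gives
\[
\E\cL_v\log\cL_v\le\kappa\,\E[B_1U/z]=\hE[\kappa AU/z].
\]
By Lemma \ref{lem:z}, the event $\cT^c$ contributes $o(1)$. On $\cT$ we have $\kappa A/z=1+o(1)$ and
\[
U\le\big(\log(B_1/A)-L\big)_++\log(1+R)+1,\qquad R=\sum_{b\ge2}\frac{B_b}{\kappa A}.
\]
By symmetry $\Cov(r(1),r(2)|\eta)\le1/(\kappa(\kappa-1))$. Hence $\hE R\le\E B_1B_2/A^2\le\exp(2c\gamma^2/\kappa^2)\le2$. Finally, $\log(B_1/A)$ is a compound Poisson variable under $\hP$, and \eqref{eq:g} shows that
\begin{equation}\label{eq:meanvar}
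\hE\log(B_1/A)=(2\Lambda x+o(1))L,\qquad\widehat{\Var}\,\log(B_1/A)=O(L).
\end{equation}
So $\E\cL_v\log\cL_v\le((2\Lambda x-1)_++o(1))L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Consider first $\Pi_0$, for which $x=\E\eta=1-o(1)$ and $B_1=e^{-yn_1}$. By \eqref{eq:g}, the edge term is $(\Lambda+o(1))L$. By \eqref{eq:tilt}, the vertex term is
\[
\E_\C\log(e^{-y\cE}/z)=\hE[\varrho\log(B_1/A)]+\E\log(A/z).
\]
Lemma \ref{lem:z} gives $\E\log(A/z)=-L+o(1)$ and $\hE\varrho^2=O(1)$. As $\hE\varrho=1$, it follows from \eqref{eq:meanvar} and Cauchy--Schwarz that the vertex term is $(2\Lambda-1+o(1))L$. Now \eqref{eq:extreme} gives the first claim.

Suppose that $\Sigma\ge0$, so that $\Lambda\le1+o(1)$. If $Q\le0.01$ or $Q\ge1-\eps_2$, then $\cB(\Pi)\le0$ by Lemmas \ref{lem:low} and \ref{lem:high} and \eqref{eq:extreme}. Otherwise $0.005\le x\le1-\eps_2$, and Lemma \ref{lem:mid} gives
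\[
\cB(\Pi)/L\le\max\{-\Lambda x^2,\,-(1-x)^2\}+o(1)<0 .\qedhere
\]
\end{proof}

\section{Upper Bound -- Interpolation}\label{sec:upper}

We use the hierarchical interpolation bound of Contucci, Dommers, Giardin\`a and Starr \cite{CDGS}; see also \cite[Section 2.3]{PanPotts}. With three levels, and with the Ruelle cascades written through the usual recursion, it reads as follows. Let $0<\zeta_0<\zeta_1<\zeta_2<1$. Let $u_i=h(U_i^0,U_i^1,U_i^2)$ be probability vectors on $[\kappa]$, where $h$ is measurable and the $U_i^j$ are i.i.d.\ uniform. For a function $X_3$ of these variables, define $X_j=\zeta_j^{-1}\log\E_je^{\zeta_jX_{j+1}}$, where $\E_j$ integrates out $(U_i^j)_i$, and put $\mathscr RX_3=X_0$. Then for every $\beta>0$, with $\gamma_\beta=1-e^{-\beta}$,
\begin{equation}\label{eq:CDGS}
\lim_{N\to\infty}\frac1N\E\log\sum_\sigma e^{-\beta H_{G_N}(\sigma)}\le\E\,\mathscr R\log\sum_b\prod_{i\le D}\big(1-\gamma_\beta u_i(b)\big)-\frac c2\,\mathscr R\log\big(1-\gamma_\beta\langle u_1,u_2\rangle\big).
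\end{equation}

\begin{prop}\label{prop:upper}
For all $\kappa\ge2$, $c>0$, $y$ and $\pi$, we have $\fm_\kappa(c)\le c/2+\Phi(y,\pi)/y$. The inequality is strict if some refinement $\Pi$ of $\pi$ has $\cB(\Pi)>0$.
\end{prop}

\begin{proof}
Fix a refinement $\Pi$ and $s\in(0,1)$. Use $U^0$ to sample $\eta$, then $U^1$ to sample $r$ given $\eta$, then $U^2$ to sample $a\sim r$. Let $u=\delta_a$ if $a$ is a color, and let $u$ be uniform if $a=*$. The two logarithms in \eqref{eq:CDGS} are then $-\beta\cE(\ba)+O(D+L)$ and $-\beta\one\{a_1=a_2\ne*\}+O(1)$, uniformly in $\beta$. Take $\zeta_1=sy/\beta$ and $\zeta_2=y/\beta$, let $\zeta_0\to0$, divide by $\beta$, and let $\beta\to\infty$. This gives $\fm_\kappa(c)\le c/2+\Phi_s/y$, where
\[
\Phi_s=\Phi(y,\pi)+\frac1s\Big(\E\log\E[\cL_v^s|\bet]-\frac c2\,\E\log\E[\cL_e^s|\eta_1,\eta_2]\Big).
\]
At $s=1$ this function equals $\Phi(y,\pi)$ and has derivative $\cB(\Pi)$. Both claims follow.
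\end{proof}

\section{Pinning and Decoupling Theorems}\label{sec:pin}

In this section we prove Theorem \ref{thm:planted}. The law of the star and the number $t$ are fixed, asymptotic notation refers to $N\to\infty$, and $\sH$ denotes entropy. We work along a subsequence that attains the limit superior.

Let $\omega$ denote the stars together with the maximum matching. For $T<n\le N$, let $\cF_{n,T}$ consist of the degrees of the vertices in $[n]$, the pairs of $\omega$ that lie inside $[n]$, and the stars $X_1,\dots,X_T$. A half-edge at a vertex of $[n]$ is \emph{free} if it is in none of these pairs. If $n=tN+o(N)$, then with high probability the number of free half-edges of value $x$ is $(1+o(1))t(1-t)\bar cp(x)N$. Let $\mu_h$ be the law of the value $x_h$ of a half-edge $h$ given $\cF_{n,T}$. Let $\Xi_{n,T}$ be the empirical distribution of $\mu_h$ over the free half-edges.

\begin{lem}\label{lem:pin}
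There are $n=tN+o(N)$ and $T=o(N)$ such that the following holds along a further subsequence, for both $n'=n-1$ and $n'=n$.
\begin{enumerate}
\item For each fixed $\ell$, the law given $\cF_{n',T}$ of the stars at $\ell$ uniformly chosen vertices of $[n']$ is at expected total variation distance $o(1)$ from the product of its marginals.
\item $\Xi_{n',T}$ converges in probability to a deterministic, $\mathfrak S$-invariant law $\Xi$ that does not depend on $n'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f$ be a concave polynomial on the simplex over $\cX$. Consider the loss $l_f(x,\mu)=f(\mu)+\nabla f(\mu)\cdot(\delta_x-\mu)$. For $x\sim\mu_0$, its mean is minimized at $\mu=\mu_0$, where it equals $f(\mu_0)$. Put
\[
\mathscr L(\omega)=\frac1N\sum_{h\text{ free}}l_f(x_h,\mu_h),\qquad R_f(n,T)=\E\mathscr L .
\]
Thus $R_f(n,T)$ is the least expected loss of any rule based on $\cF_{n,T}$. It is bounded and nonincreasing in $T$, and $R_f(n,T)\le R_f(n-1,T)+O(1/N)$. The quantity $S(n,T)=\sH(X_n|\cF_{n,T})$ is also bounded and nonincreasing in $T$.

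Let $T'=\lceil N^{0.7}\rceil$, and average over $tN\le n\le tN+\sqrt N$ and $T\le N^{0.8}$. The sums telescope, so we can choose $n$ and $T$ such that
\begin{equation}\label{eq:flat}
R_f(n,T)-R_f(n-1,T),\qquad R_f(n',T)-R_f(n',T+T'),\qquad S(n',T)-S(n',T+T')
\end{equation}
all tend to zero, for every concave polynomial $f$ with rational coefficients.

By exchangeability, the conditional relative entropy of $\ell$ distinct unpinned stars with respect to the product of their marginals is $\sum_{i<\ell}(S(n',T)-S(n',T+i))$. So Pinsker's inequality gives (1).

For (2), we show that $\mathscr L$ concentrates. Suppose that for some $\xi>0$ the event $\mathcal A=\{\mathscr L\le R_f(n',T)-\xi\}$ has probability at least $\xi$ along a subsequence. Define the distance between $\omega$ and $\omega'$ as the number of vertices whose star or list of partners differs, and let $d(\omega)$ be the distance to $\mathcal A$.

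Given the stars, switching two half-edges of equal value changes $d$ by $O(1)$. So the usual switching martingale \cite{Wormald} shows that its conditional variance is $O(N)$. If one star is changed, the two uniform matchings can be coupled to differ in $O(1)$ pairs. So the conditional mean of $d$ has variance $O(N)$, by Efron--Stein. As $d=0$ with probability at least $\xi$, we get $d\le N^{0.6}$ with high probability.

Given $\cF_{n',T}$, list all data sets that differ from it at no more than $N^{0.6}$ vertices. The list has size $\exp(O(N^{0.6}\log N))$. Each data set supplies guesses $(\mu_h)$, which we complete arbitrarily where they are undefined. With high probability, one of these families of guesses has loss at most $R_f(n',T)-\xi+o(1)$ on the true $\omega$. Now reveal the stars at $T'$ further vertices, chosen uniformly. By Hoeffding's inequality and a union bound, this sample estimates the losses of all families in the list to within $o(1)$. Choosing the best family on the sample and using exchangeability, we obtain
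\[
R_f(n',T+T')\le R_f(n',T)-\xi+o(1),
\]
which contradicts \eqref{eq:flat}.

So $\mathscr L$ has no lower deviations from its mean. Being bounded, it concentrates, and then so does $\E[\mathscr L|\cF_{n',T}]=N^{-1}\sum_{h\text{ free}}f(\mu_h)$. Every polynomial is a difference of concave ones, so $\Xi_{n',T}$ converges to a deterministic limit along a subsequence. By \eqref{eq:flat} the limit is the same for both values of $n'$. It is $\mathfrak S$-invariant because the law of $\Xi_{n',T}$ is.
\end{proof}

Fix these $n$ and $T$, and write $\cF=\cF_{n,T}$. The barycenter of $\Xi$ is $p$. Hence $W(d\mu|x)=\mu(x)\Xi(d\mu)/p(x)$ is a channel whose posterior has law $\Xi$.

\begin{lem}\label{lem:cavity}
The channel $W$ is invariant. In the notation of Theorem \ref{thm:planted},
\[
\sH(X_n|\cF)\to\sH(X|D,Y_1,\dots,Y_D),\qquad
\E\sum_{h\text{ at }n,\text{ not free}}\sH(\mu_h)\to\bar ct\,\sH(x|Y,Y').
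\]
\end{lem}

\begin{proof}
The stars and pairs inside $[n-1]$ depend on $X_n,\dots,X_N$ only through the total number of half-edges of each value. These totals have entropy $O(\log N)$, and $X_n,\dots,X_N$ are i.i.d. So the mutual information between $X_n$ and the stars and pairs inside $[n-1]$ is $O(N^{-1}\log N)$.

Now condition on all stars and on the pairs inside $[n-1]$. Half-edges of equal value are interchangeable. Up to $o(1)$ in total variation, each half-edge $i$ at $n$ is therefore paired into $[n-1]$ independently with probability $t$. Its partner is then a uniform free half-edge of value $\bar x_i$. Let $N_0$ be the number of free half-edges in $[n-1]$. Up to the same error, the probability that exactly the half-edges $i\in I$ are paired, with partners $h_i$, is
\[
t^{|I|}(1-t)^{D-|I|}\prod_{i\in I}\frac{\one\{x_{h_i}=\bar x_i\}}{N_0\,p(x_i)} .
\]
Average this over the stars in $[n-1]$ given $\cF_{n-1,T}$. Since $N_0$ is of order $N$, Lemma \ref{lem:pin}(1) allows us to replace each indicator by $\mu_{h_i}(\bar x_i)$, at a further cost $o(1)$ in total variation. By Lemma \ref{lem:pin}(2), the posterior of $X_n$ given $\cF$ thus converges in law to the posterior of $X$ given $(D,Y_1,\dots,Y_D)$, jointly with $I$. This proves the first limit.

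At a free half-edge of $n$, the limiting posterior is that of $\mathsf T_tW$. By exchangeability of the unpinned vertices, its law is also the limit of $\Xi_{n,T}$, namely $\Xi$. So $W$ is invariant. At a paired half-edge, the limiting data are conditionally independent outputs of $\mathsf T_tW(\cdot|x)$ and $W(\cdot|\bar x)$. This gives the second limit.
\end{proof}

\begin{lem}\label{lem:count}
We have
\[
\sH(X_1,\dots,X_n|\cF)\le\sum_{v\le n}\sH(X_v|\cF)-\frac12\,\E\sum_{h\text{ not free}}\sH(\mu_h)+o(N).
\]
\end{lem}

\begin{proof}
Let $\mathbf X$ consist of $k$ conditionally independent copies of $(X_1,\dots,X_n)$ given $\cF$. Then
\[
k\,\sH(X_1,\dots,X_n|\cF)=\sH(\mathbf X)+\sH(\cF|\mathbf X)-\sH(\cF).
\]
We bound the three terms, with implied constants that do not depend on $k$.

The $k$ stars at a vertex $v$ are conditionally i.i.d., so they depend on $\cF$ only through their empirical distribution. That distribution has entropy $O(\log k)$. Hence $\sH(\mathbf X)\le k\sum_v\sH(X_v|\cF)+O(N\log k)$.

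Let $P$ be the number of pairs in $\cF$. Each of the $2P$ paired half-edges carries a word in $\cX^k$. Let $N_w$ be the number that carry $w$, and let $\hat p=(N_w/2P)_w$. Given $\mathbf X$, the data $\cF$ are determined by the set of paired half-edges and by one of at most $\prod_wN_w^{N_w/2}$ matchings. So
\[
\sH(\cF|\mathbf X)\le\E\big[P\log N-P\,\sH(\hat p)\big]+O(N).
\]
By Lemma \ref{lem:pin}(1) with $\ell=2$, $\hat p$ is within $o(1)$, in probability, of the average of $\mu_h^{\otimes k}$ over the paired half-edges. By concavity, $\E[P\,\sH(\hat p)]\ge\frac k2\E\sum_h\sH(\mu_h)-o(N)$.

Finally, given the true stars and the set of paired half-edges, the pairs are uniform among all compatible matchings of that set. Stirling's formula gives $\sH(\cF)\ge\E P\log N-O(N)$.

Combine the three bounds, divide by $k$, and let first $N$ and then $k$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:planted}]
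The degrees have the same law in $G_N^*$ and $G_N^0$. By Stirling's formula, the entropy of the planted pairing given the stars is smaller than that of a uniform pairing by $N\bar c\,\sH(p)/2+o(N)$. The chain rule then gives
\[
\KL(G_N^*\|G_N^0)=\sH(X_1,\dots,X_N|G_N^*)-N\Big(\sH(X|D)-\frac{\bar c}2\sH(p)\Big)+o(N).
\]
The pinned stars and the set of half-edges missed by $\omega$ have entropy $o(N)$. Therefore
\[
\sH(X_1,\dots,X_N|G_N^*)\le\sH(X_1,\dots,X_n|\cF)+(N-n)\sH(X|D)+o(N).
\]
Let $I_v=\sI(X;Y_1,\dots,Y_D|D)$ and $I_e=\sI(x;Y,Y')$. Lemmas \ref{lem:cavity} and \ref{lem:count} and exchangeability yield
\[
\frac1N\KL(G_N^*\|G_N^0)\le-tI_v+\frac{\bar ct^2}2I_e+\frac{\bar c}2(1-t^2)\sH(p)+o(1).
\]
Since $I_v\le\bar c\log|\cX|$ and $\sH(p)\le\log|\cX|$, the theorem follows.
\end{proof}

\section{Lower Bound via Planting}\label{sec:lower}

The goal of this section is the following bound.

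\begin{prop}\label{prop:lower}
Assume \eqref{eq:range} and $\Sigma(y,\pi_y)\ge0$. Then $\fm_\kappa(c)\ge c/2-e(y)$, where
\[
e(y)=-(\partial_y\Phi)(y,\pi_y)=\E_\C\cE-\frac c2\,\E\frac{e^{-y}\eta_1\eta_2/\kappa}{1-\gamma\eta_1\eta_2/\kappa}.
\]
\end{prop}

Here $\kappa$, $c$ and $y$ are fixed. Asymptotic notation refers to a mesh size $\delta\to0$ with $1/\delta\in\mathbb N$, unless $N$ is mentioned.

\subsection{The discretized star}

Let $\Delta=\lceil\log(1/\delta)\rceil$. For $j=0,1,2$, let $D_j$ be $\Poi(c)$ conditioned to be at most $\Delta-j$. For small $\delta$, passing from $D$ to $D_j$ multiplies expectations of nonnegative functions by at most $2$. Let $R(u,\cdot)$ be the law with mean $u$ that is supported on the two points of $\delta\mathbb Z$ nearest to $u$.

By Lemma \ref{lem:tie} and Brouwer's theorem, there is a law $\pi^\delta\in\cK$ on $\delta\mathbb Z\cap[0,1]$ that is fixed by the map $\pi\mapsto\E R(F(\eta_1,\dots,\eta_{D_1}),\cdot)$. By the uniqueness in Lemma \ref{lem:SP}, $\pi^\delta\to\pi_y$. Let $\C_j$ be the cavity law with $D_j$ inputs and labels from $\pi^\delta$.

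A \emph{state} is a pair $m=(\eta,a)$ in the support $\cM$ of $\nu(\eta,a)=\pi^\delta(\eta)q_\eta(a)$. The \emph{output} of a list $\bm$ of fewer than $\Delta$ states is the random state $o=(\eta',a')$, where $a'=\WP(\ba)$ and $\eta'$ is drawn with probability
\[
R(F,\eta')\,q_{\eta'}(a')/q_F(a'),\qquad F=F(\bet).
\]
These probabilities sum to one because $q_\eta$ is affine in $\eta$. We have $|\eta'-F|\le\delta$, and under $\C_1$ the output has law exactly $\nu$.

For fixed $a'$, the law of $\eta'$ is stochastically increasing in $F$, and its mean is $2$-Lipschitz in $F$. Indeed, if $a'$ is a color and $u\le F\le u+\delta$ with $u\in\delta\mathbb Z$, the mean is $u+(F-u)(u+\delta)/F$. The case $a'=*$ is symmetric under $\eta\mapsto1-\eta$.

To define the star, draw $(m_i)_{i\le D_0}$ from $\C_0$. Independently for each $i$, let $o_i=(\eta_i',a_i')$ be an output of the list $\bm_{-i}$ of the other states. Then \emph{keep} the entry $i$ with probability
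\[
\frac{1-\gamma\eta_iF(\bet_{-i})/\kappa}{1+\delta-\gamma\eta_i\eta_i'/\kappa}\in[1-4\delta,1).
\]
Set $x_i=(m_i,o_i)$ if $i$ is kept, and $x_i=\dagger$ otherwise. Thus $\cX=\cM^2\cup\{\dagger\}$. The involution swaps the two states and fixes $\dagger$, and $\mathfrak S$ permutes the colors.

By \eqref{eq:add}, the joint law of a marked state $m=(\eta,a)$ and the remaining list $\bm$ in the size-biased star is
\[
\C_1(\bm)\,\nu(m)\,\chi(a,\WP(\ba))\big/\big(1-\gamma\eta F(\bet)/\kappa\big).
\]
The denominator cancels against the probability of keeping the entry. This has two consequences. First,
\[
p(m,o)=\frac{\nu(m)\nu(o)\chi(a,a')}{1+\delta-\gamma\eta\eta'/\kappa}
\]
is symmetric, as Theorem \ref{thm:planted} requires. Second, given that the marked entry is $(m,o)$, the remaining list has law $\C_1(\cdot\,|\,\text{output}=o)$, which does not depend on $m$. The same factorization shows that for $f\ge0$ and $j=0,1$,
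\begin{equation}\label{eq:dom}
\E_{\C_j}\sum_if(m_i,\bm_{-i})\le2c\,\E_{\C_{j+1}}\sum_{m}\nu(m)f(m,\bm).
\end{equation}
We also record that, by Lemma \ref{lem:tie},
\begin{equation}\label{eq:tie2}
\tau:=\E_{\C_2}\Theta/\kappa\le2\kappa^{-\eps/4}/c .
\end{equation}

\subsection{The planting is quiet}

Take $t=1-\delta$, and let $W$ be any invariant channel for this star. We first show that $W(\cdot|(m,o))$ hardly depends on $m$. The channels $W_\ell=\mathsf T_t^\ell W$ are all equivalent to $W$. Let $d_\ell(o;m,\tilde m)$ be the total variation distance between $W_\ell(\cdot|(m,o))$ and $W_\ell(\cdot|(\tilde m,o))$. Put $s=1-\eps/20$.

\begin{lem}\label{lem:forget}
For all large $\ell$ and all $m,\tilde m\in\cM$, we have $\sum_o\nu(o)d_\ell(o;m,\tilde m)\le17c\,\delta^{1-s}$.
\end{lem}

\begin{proof}
Let $w(m,\tilde m)$ equal $1$ if the two warnings differ, and $|\eta-\tilde\eta|^s$ otherwise. Put
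\[
K_\ell=\max_{m\ne\tilde m}\frac{\sum_o\nu(o)d_\ell(o;m,\tilde m)}{w(m,\tilde m)}<\infty .
\]
To compare the inputs $(m,o)$ and $(\tilde m,o)$ of $W_{\ell+1}$, use the same remaining list $\bm$ for both. For each $i$, couple monotonically the outputs $o_i$ of $(m,\bm_{-i})$ and $\tilde o_i$ of $(\tilde m,\bm_{-i})$. These do not depend on $m_i$. If $i$ is kept in both stars, the two reports on it can be coupled except with probability $d_\ell(m_i;o_i,\tilde o_i)$. Summing over $o$ and using \eqref{eq:dom}, we get
\[
\sum_o\nu(o)d_{\ell+1}(o;m,\tilde m)\le8c\delta+2cK_\ell\,\E_{\C_2}w(o',\tilde o'),
\]
where $o'$ and $\tilde o'$ are the coupled outputs of $(m,\bm)$ and $(\tilde m,\bm)$.

The warnings of $o'$ and $\tilde o'$ agree if $a=\tilde a$. In general they differ only if $|M^+(\ba)|\ge2$ and $M^+(\ba)$ contains $a$ or $\tilde a$, which has probability at most $2\tau$. On the event that they agree, Lemma \ref{lem:SP} shows that the difference of the labels has expectation at most $4\tau|\eta-\tilde\eta|$. By Jensen's inequality,
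\[
\E_{\C_2}w(o',\tilde o')\le\big(2\tau+(4\tau)^s\big)w(m,\tilde m).
\]
By \eqref{eq:tie2} and $c\le\kappa^2$, we have $2c(2\tau+(4\tau)^s)\le1/2$. Also $w(m,\tilde m)\ge\delta^s$ for $m\ne\tilde m$. Hence $K_{\ell+1}\le8c\delta^{1-s}+K_\ell/2$. Since $w\le1$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:quiet}
If $\Sigma(y,\pi_y)\ge0$, then $\limsup_{\delta\to0}\limsup_{N\to\infty}N^{-1}\KL(G_N^*\|G_N^0)=0$.
\end{lem}

\begin{proof}
We have $(1-t)\log|\cX|\to0$. By Theorem \ref{thm:planted}, it suffices to show that $\limsup B_t(W)\le0$ along any sequence $\delta\to0$ and any choice of invariant channels $W$. We pass to subsequences freely.

The state $m_0=(0,*)$ lies in $\cM$, since $F$ vanishes on the empty list. Fix $\ell$ as in Lemma \ref{lem:forget}, and define a channel on $\cM$ by $W^\circ(\cdot|o)=W_\ell(\cdot|(m_0,o))$. By Lemma \ref{lem:forget} and \eqref{eq:dom}, we may replace the report $W_\ell^t(\cdot|\bar x_i)$ on every entry of a star by an output $Y_i^\circ$ of $W^\circ(\cdot|m_i)$, at a total cost $O(\delta^{1-s})$ in total variation. For $m\sim\nu$, let $\mu$ be the posterior of $m$ given an output of $W^\circ$. We regard $\mu$ as a random probability measure on the compact set $[0,1]\times\cV$. Its law is invariant under permutations of the colors, and we may assume that it converges.

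\emph{Step 1: the limit is an invariant refinement.} The channel $W^\circ$ is equivalent to $o\mapsto W_{\ell+1}(\cdot|(m_0,o))$. By the replacement just described, the latter is within $o(1)$ of the following experiment: draw $\bm$ from $\C_1$, and infer its output from the $Y_i^\circ$. For $\Poi(c)$ many independent copies $\mu_i$ of the limit $\mu$, put
\[
\cL=\int\frac{e^{-y\cE(\ba)}}{z(\bet)}\prod_i\mu_i(d\eta_i,da_i),
\]
and let $\mu'$ be the image of this weighted measure under $(\bet,\ba)\mapsto(F(\bet),\WP(\ba))$, divided by $\cL$. For each $D$ the weight is continuous and positive, and it is at most $(1-1/\kappa)^{-D}$. So in the limit $\E f(\mu)=\E[\cL f(\mu')]$ for all continuous $f$, and $\E\mu(d\eta,a)=\pi_y(d\eta)q_\eta(a)$.

Iterate this equation $k$ times. It represents $\mu$ as the posterior of the state at the root of a tree, given data that include the first $k$ generations of that tree. The weights have conditional mean one given the labels. So the tree and its labels are distributed as in Lemma \ref{lem:SP}, and the expected posterior variance of the label is at most $2^{-k}$. Hence $\mu=\delta_\eta\otimes r$ almost surely. The law $\Pi$ of $(\eta,r)$ is a refinement of $\pi_y$, we have $\cL=\cL_v$, and the equation for $\mu$ is \eqref{eq:RDE}. Thus $\Pi$ is invariant.

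\emph{Step 2: $B_t(W)\to\cB(\Pi)$.} Suppose that the hidden variable takes $K$ values, and that its joint law with the data changes by $\xi$ in total variation. Then the mutual information changes by $O(\xi\log(K/\xi))$; see \cite{Winter}. In our case the hidden variable consists of all the $m_i$, $o_i$ and $x_i$, so $\log K=O(\log^2(1/\delta))$, while $\xi=O(\delta^{1-s})$. Therefore
\[
B_t(W)=\frac{\bar c}2\,\sI(m,o;Y^\circ,\tilde Y^\circ)-\sI(\bm;(Y_i^\circ)|D_0)+o(1).
\]
Here $(m,o)$ has law $p^\circ(m,o)=\nu(m)\nu(o)\chi(a,a')/(1-\gamma\eta\eta'/\kappa)$, and $Y^\circ,\tilde Y^\circ$ are outputs of $W^\circ$ at $m$ and $o$.

Let $\overline W=\sum_m\nu(m)W^\circ(\cdot|m)$ and $j(m)=\KL(W^\circ(\cdot|m)\|\overline W)$. Let $\cL_e^\delta$ and $\cL_v^\delta$ be the densities of the laws of the two sets of data with respect to products of $\overline W$. The two mutual informations are
\[
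2\E_{p^\circ}j(m)-\E\cL_e^\delta\log\cL_e^\delta\qquad\text{and}\qquad\E_{\C_0}\sum_ij(m_i)-\E\cL_v^\delta\log\cL_v^\delta .
\]
Since $|\eta'-F|\le\delta$, the law of a marked state under $\C_0$ is within a factor $1+O(\delta)$ of the first marginal of $p^\circ$. Also $\sum_m\nu(m)j(m)\le\log|\cM|$. So the terms involving $j$ cancel in $B_t(W)$ up to $O(\delta\log(1/\delta))$. The densities are continuous functions of the posteriors, bounded by $(1-1/\kappa)^{-1}$ and $(1-1/\kappa)^{-D}$. They converge in law to $\cL_e$ and $\cL_v$, and so $B_t(W)\to\cB(\Pi)$.

By Theorem \ref{thm:char}, $\cB(\Pi)\le0$.
\end{proof}

\subsection{From warnings to a cut}

\begin{lem}\label{lem:cut}
For every $\xi>0$ and all small $\delta$, $\min_\sigma H_{G_N^*}(\sigma)\le(e(y)+\xi)N$ with high probability as $N\to\infty$.
\end{lem}

\begin{proof}
Let $\cE_v$ and $M_v$ be computed from the warnings of the states $m_i$ at $v$. For an edge $uv$, let $a_{uv}$ be the warning received along it at $v$. If $\sigma_v\in M_v$ for all $v$, then, up to one unpaired half-edge,
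\begin{equation}\label{eq:energy}
H(\sigma)=\sum_v\cE_v+\sum_{uv}\vartheta_{uv},\qquad\vartheta_{uv}=\one\{\sigma_u=\sigma_v\}-\one\{\sigma_v=a_{uv}\}-\one\{\sigma_u=a_{vu}\}.
\end{equation}
Call an edge \emph{sound} if it is not a loop, belongs to the maximum matching, and has a value other than $\dagger$. With high probability all but $O(\delta N)$ edges are sound. On a sound edge, $a_{uv}$ is $\WP$ of the other warnings at $u$, and likewise for $a_{vu}$.

Fix a sound edge. Let $n^u$ and $n^v$ be the color counts at its endpoints without this edge, and put
\[
\Psi(b,b')=n^u_b+n^v_{b'}+\one\{b=b'\}.
\]
Then $\min_{b'}\Psi(b,b')=n_b^u+\one\{b=a_{vu}\}+\min n^v$. So the set of minimizers of $\Psi$ projects onto $M_u$, and by symmetry onto $M_v$. Its minimum is $\cE_u+\cE_v-\one\{a_{uv}=a_{vu}\ne*\}$. On $M_u\times M_v$ we have $\Psi=\cE_u+\cE_v+\vartheta_{uv}$. Call $(\sigma_u,\sigma_v)$ \emph{good} if it minimizes $\Psi$. For a good pair, $\vartheta_{uv}=-\one\{a_{uv}=a_{vu}\ne*\}$.

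If $M_u$ or $M_v$ is a singleton, every pair in $M_u\times M_v$ is good, by the projection property. The same holds if $M_u\cap M_v=\emptyset$. Indeed, if $a_{uv}$ is a color it lies in $M_u$, and similarly for $a_{vu}$, so $\vartheta_{uv}$ vanishes on $M_u\times M_v$. Call the remaining sound edges \emph{active}. On any forest of active edges, the projection property lets us choose colors $\sigma_v\in M_v$ one at a time so that all its edges are good.

We claim that only $o(N)$ edges lie on cycles of active edges, as $N\to\infty$. The planted graph converges locally to the tree in which a half-edge of value $x$ leads to a size-biased star with marked entry $\bar x$. Consider a vertex $v$ of this tree that is entered through a half-edge of value $(m,o)$. Let $\phi_\ell(m,o,b)$ be the expected number of active paths of length $\ell$ that descend from $v$, on the event that $b\in M_v$ and $|M_v|\ge2$. Put $\phi_\ell=\max_{m,b}\sum_o\nu(o)\phi_\ell(m,o,b)$, so that $\phi_0\le1$.

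If a path leaves $v$ through the entry $i$, then $M_v\subset M^+(\ba_{-i})$, where $\ba_{-i}$ omits both half-edges of the path. The next vertex must have a color of $M_v$ in its own list. So \eqref{eq:dom} and \eqref{eq:tie2} give
\[
\phi_{\ell+1}\le2c\,\max_b\E_{\C_2}\big[|M^+|\,;\,b\in M^+,\ |M^+|\ge2\big]\,\phi_\ell=2c\tau\phi_\ell\le\phi_\ell/2 .
\]
Since $p\le2\,\nu\otimes\nu$ on $\cM^2$, the root starts an active path of length $\ell$ with probability $O(2^{-\ell})$. A vertex on an active cycle starts non-backtracking active walks of every length, and the claim follows.

We can therefore make all but $O(\delta N)$ edges good. By \eqref{eq:energy} and the law of large numbers, with high probability
\[
\frac1N\min_\sigma H\le\E_{\C_0}\cE-\frac{\bar c}2\,p(a=a'\ne*)+O(\delta),
\]
and the right side tends to $e(y)$ as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
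Let $G_N'$ be the configuration model with i.i.d.\ $\Poi(c)$ degrees. Given its number of edges, their endpoints are independent and uniform. So $\min H_{G_N'}/N$ converges to $c/2-\fm_\kappa(c)$. It does so with exponentially small probabilities of deviation, by the bounded differences inequality and Poisson tail bounds. We have
\[
\KL(G_N^*\|G_N')=\KL(G_N^*\|G_N^0)-N\log\P(\Poi(c)\le\Delta).
\]
By Lemma \ref{lem:quiet}, this is at most an arbitrarily small multiple of $N$ when $\delta$ is small and $N$ is large. For any event $\mathcal A$,
\[
\P(G_N^*\in\mathcal A)\log\frac1{\P(G_N'\in\mathcal A)}\le\KL(G_N^*\|G_N')+\log2 .
\]
By Lemma \ref{lem:cut}, the event $\min H_{G_N'}\le(e(y)+\xi)N$ is therefore not exponentially unlikely, for any $\xi>0$. Hence $c/2-\fm_\kappa(c)\le e(y)$.
\end{proof}

\section{Proof of the Exact Formula}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
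Proposition \ref{prop:upper} gives $\fm_\kappa(c)\le\cP_\kappa(c)$. Taking $\pi=\delta_0$ shows that $\cP_\kappa(c)\le c/2$.

Suppose first that $(2-\eps_1)L\le\lambda\le\kappa^{2\theta-\eps}$. The function $\Lambda$ increases from $0$ to $\lambda/(2L)>1-\eps_1$, so $\cJ$ is a nonempty interval. The function $\Sigma(y)=\Sigma(y,\pi_y)$ is continuous on $\cJ$. By Theorem \ref{thm:char}, it is positive at the left endpoint, and negative at the right endpoint if there is one.

If $\Sigma(y)=0$ for some $y\in\cJ$, then $e(y)=-\Phi(y,\pi_y)/y$. Proposition \ref{prop:lower} gives
\[
\fm_\kappa(c)\ge\frac c2+\frac{\Phi(y,\pi_y)}y\ge\cP_\kappa(c).
\]
So equality holds, and $(y,\pi_y)$ attains the infimum.

Otherwise $\Sigma>0$ on $\cJ$, and $\cJ$ is unbounded. Since $z\ge(1-1/\kappa)^D$,
\[
e(y)\le\E_\C\cE\le e^{-y}\,\E\big[D(1-1/\kappa)^{-D}\big]\to0\qquad\text{as }y\to\infty .
\]
Proposition \ref{prop:lower} then gives $\fm_\kappa(c)=c/2=\cP_\kappa(c)$.

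When $\lambda=(2-\eps_1)L$ we have $\Lambda\le1-\eps_1/2$, so the second case occurs. Since $c/2-\fm_\kappa(c)$ is nonnegative and nondecreasing in $c$, it follows that $\fm_\kappa(c)=c/2=\cP_\kappa(c)$ for all smaller $c$ as well.
\end{proof}

\section{Proofs regarding Large Degrees}\label{sec:large}

We now assume that $\lambda\ge\kappa^{2\theta+\eps}$. We first locate the minimizer in \eqref{eq:Phi}. We then perturb it by a second step of replica symmetry breaking, a strategy used for NAE-SAT in \cite{BSZ}. For $\mu\ge\kappa^{0.3}$, bounded $x$, and integers $j=\mu+x\sqrt{\mu L}$, Stirling's formula gives
\begin{equation}\label{eq:llt}
\P(\Poi(\mu)=j)=\mu^{-1/2}\kappa^{-x^2/2+o(1)} .
\end{equation}

\begin{lem}\label{lem:locate}
The infimum in \eqref{eq:Phi} is attained. Every minimizer $(y,\pi)$ satisfies $T\pi=\pi$, $\Sigma(y,\pi)=0$, $\int\eta\,d\pi=1-o(1)$ and $y=(2+o(1))\sqrt{L/\lambda}$.
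\end{lem}

\begin{proof}
Let $\bar\eta_j=\int\eta^jd\pi$, $u=y\sqrt{\lambda/L}$ and $S=\sqrt{\lambda L}$. Expanding the logarithms shows that $\lambda/2+\Phi/y=G_1+G_2+G_3$, where
\[
G_1=\frac\lambda2+\frac c{2y}\log\Big(1-\frac\gamma\kappa\Big),\qquad G_2=\frac{\E\log(z/A)}y,\qquad G_3=\frac c{2y}\sum_{j\ge1}\Big(\frac\gamma\kappa\Big)^j\frac{(1-\bar\eta_j)^2}j .
\]
Here $G_1=(1+O(1/\kappa))\frac\lambda2(1-\gamma/y)$, which is $(1+o(1))uS/4$ when $y=o(1)$. Also $0\le G_2\le S/u$ and $G_3\ge0$. The choice $u=2$, $\pi=\delta_1$ gives a total of at most $(1+o(1))S$.

Suppose that the total is at most $1.005S$. The bound on $G_1$ forces $u\le5$, and then the bound on $G_3$ forces $\bar\eta_1=1-o(1)$. Under $\P$ the counts are i.i.d.\ $\Poi(\lambda\bar\eta_1)$, so \eqref{eq:llt} gives $\E\cE\le\lambda\bar\eta_1-(\sqrt2-o(1))S$. By Jensen's inequality,
\[
G_2\ge-\E\cE+\lambda\bar\eta_1\gamma/y\ge(\sqrt2-u/2-o(1))S .
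\]
If $u\le1.6$, the total is then at least $1.01S$, a contradiction. So $1.6\le u\le5$, and a minimizer exists by compactness. In this range Lemma \ref{lem:z} applies, and gives $G_2=(1-o(1))S/u$. Hence a minimizer has $u/4+1/u\le1+o(1)$, that is, $u=2+o(1)$.

Stationarity in $y$ means that $\Sigma=0$. Let $\bar\eta_j'$ be the moments of $T\pi$. By \eqref{eq:add}, the derivative of $\Phi(y,\cdot)$ at $\pi$ in the direction $T\pi-\pi$ is
\[
-c\sum_{j\ge1}\Big(\frac\gamma\kappa\Big)^j\frac{(\bar\eta_j'-\bar\eta_j)^2}j .
\]
At a minimizer this is nonnegative, so $T\pi=\pi$.
\end{proof}

Fix a minimizer $(y,\pi)$.

\begin{lem}\label{lem:tielower}
We have $\C(|M|=2)\ge\lambda^{-1/2}\kappa^{-\theta-o(1)}$.
\end{lem}

\begin{proof}
By \eqref{eq:tilt} and $z\le\kappa A$, we have $\C(|M|=2)\ge\frac12\hP(1\in M,|M|=2)$. Under $\hP$ the counts are independent and Poisson. The means of $n_2,\dots,n_\kappa$ equal some $\mu=(1+o(1))\lambda$, and the mean of $n_1$ is $\mu e^{-y}=\mu-(2+o(1))\sqrt{\mu L}$. Let $j$ be an integer within $\sqrt\mu$ of $\mu-(1+L^{-1/4})\sqrt{2\mu L}$. By \eqref{eq:llt},
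\[
\hP(n_1=j)=\mu^{-1/2}\kappa^{-(2-\sqrt2)^2/2+o(1)}=\mu^{-1/2}\kappa^{-\theta+o(1)},\qquad(\kappa-1)\hP(n_2=j)=\mu^{-1/2}\kappa^{o(1)}.
\]
By the Chernoff bound, $\kappa\hP(n_2\le j)\le\kappa e^{-(\mu-j)^2/(2\mu)}=o(1)$. So all the other counts exceed $j$ with probability $1-o(1)$. Summing over $j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Consider the refinements $\Pi_s=(1-s)\Pi_0+s\Pi_1$, in which a warning is erased with probability $s$. By \eqref{eq:extreme} and Lemma \ref{lem:locate}, $\cB(\Pi_0)=0$. We will show that the first derivative of $\cB(\Pi_s)$ at $s=0$ vanishes and that the second is positive. Then $\cB(\Pi_s)>0$ for small $s$, and Proposition \ref{prop:upper} completes the proof.

The inputs form a Poisson process of intensity $c\Pi_s$. So the $j$th derivative of the vertex term at $s=0$ is obtained by adding $j$ inputs to the process of intensity $c\Pi_0$ and integrating them against $c^j(\Pi_1-\Pi_0)^{\otimes j}$.

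By \eqref{eq:add}, adding an input $(\eta,r)$ multiplies $\cL_v$ by the edge ratio $\cL_e$ of $(\eta,r)$ and $(F,\delta_{\WP})$. The term $\cL_e\cL_v\log\cL_v$ is affine in $r$, so it integrates to zero. Under $\C$ the pair $(F,\delta_{\WP})$ has law $\Pi_0$, because $T\pi=\pi$. So the first derivative of the vertex term is $c\iint\cL_e\log\cL_e\,d\Pi_0\,d(\Pi_1-\Pi_0)$. This is also the first derivative of the edge term.

Next add two inputs with labels $\eta$ and $\eta'$, and hold the other warnings $\ba$ fixed. Let $I$ be the mutual information of $a$ and $a'$ under the law
\[
P(a,a')\propto q_\eta(a)q_{\eta'}(a')e^{-y\cE(a,a',\ba)} .
\]
The second difference of $\cL_v\log\cL_v$ equals $I$ times the value of $\cL_v$ with both new warnings erased. That value is at least half the value of $\cL_v$ without the two inputs. So the second derivative of the vertex term is at least $\frac12c^2\,\E_\C I$, where $\eta,\eta'\sim\pi$ are independent of the rest. In the same way, the second derivative of the edge term is $c$ times the mean mutual information of the two warnings on an edge. By \eqref{eq:g}, it is at most $2c\gamma^2/\kappa$.

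Suppose that $M(\ba)=\{b,b'\}$. Then the two new warnings raise $\cE$ exactly when $\{a,a'\}=\{b,b'\}$. Let $P'$ be the product of the marginals of $P$. A direct computation gives
\[
P'(b,b')\ge\frac{\eta\eta'}{2\kappa^2},\qquad P(b,b')\le\frac{1-\gamma}{(1-\gamma/\kappa)^2}\,P'(b,b')\le\Big(1-\frac\gamma2\Big)P'(b,b').
\]
Relative entropy dominates $\sum(\sqrt P-\sqrt{P'})^2$, so $I\ge\gamma^2\eta\eta'/(32\kappa^2)$ on this event. By Lemmas \ref{lem:locate} and \ref{lem:tielower},
\[
\frac{d^2}{ds^2}\cB(\Pi_s)\Big|_{s=0}\ge\frac{c\gamma^2}\kappa\Big(\frac{1-o(1)}{64}\,\lambda\,\C(|M|=2)-2\Big)\ge\frac{c\gamma^2}\kappa\big(\kappa^{\eps/2-o(1)}-2\big)>0 .\qedhere
\]
\end{proof}

\end{document}
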